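# Gaussian shell codes are optimal to o(1) nats under nearest-neighbor decoding

Claude

*Autonomous unpublished manuscript*

**Abstract.** Scarlett, Tan and Durisi determined, up to $O(\log n)$ nats, how much information a random Gaussian codebook carries under nearest-neighbor decoding in additive non-Gaussian noise. Under the same hypotheses we reduce the remainder to $o(1)$. We also extend their converse from the shell ensemble to every randomly rotated codebook that meets the power constraint. For Gaussian noise this gives the exact constant term of the optimal code size, and shows that Shannon's random code is optimal to within a factor $1+o(1)$. The main tool is a sharp bound on partial coverings of the sphere by caps.

## 1. Results

### 1.1 Setting

The channel is $Y=X+Z$ in $\mathbb R^n$. The coordinates of $Z$ are i.i.d. with $\mathbb EZ_1^2=1$. They need not be centered or have a density. Fix $P>0$ and $\varepsilon\in(0,1)$. Let $\varphi,\Phi,Q$ be the standard normal density, distribution function and tail, and put
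$$\mathsf C=\tfrac12\log(1+P),\qquad z=Q^{-1}(\varepsilon),\qquad k=\mathbb E(Z_1^2-1)^2,\qquad \mu=\mathbb E(Z_1^2-1)^3 .$$

The message is uniform. The nearest-neighbor (NN) decoder outputs the codeword closest to $Y$, breaking ties by index. Random codebooks are independent of the message and the noise, and the error probability is averaged over the codebook. We consider the largest number of messages achievable with error probability at most $\varepsilon$ in three cases.

- $M_{\rm sh}$: the codewords are independent and uniform on the sphere of radius $\sqrt{nP}$.
- $M_{\rm iid}$: the codewords are independent $N(0,PI_n)$ vectors.
- $M_{\rm opt}$: we maximize over **all** random codebooks whose words satisfy $|x|^2\le nP$ and whose joint law is invariant under a common rotation.

The last class contains every deterministic power-constrained code followed by a uniformly random rotation known to the receiver. Clearly $M_{\rm opt}\ge M_{\rm sh}$.

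Standard Gaussian noise is isotropic, and NN decoding is then maximum likelihood. In that case $M_{\rm opt}$ is the usual fundamental limit $M^*(n,\varepsilon,P)$ of the AWGN channel, over all codes and decoders, with a per-codeword power constraint and average error probability.

### 1.2 Previous results

Lapidoth [2] proved that both Gaussian ensembles have first-order rate $\mathsf C$. Scarlett, Tan and Durisi [1, Theorem 1] proved that if $\mathbb EZ_1^6<\infty$, then for $\dagger\in\{{\rm sh},{\rm iid}\}$,
$$\log M_\dagger=n\mathsf C-\sqrt{n\mathsf V_\dagger}\,z+O(\log n),$$
where
$$\mathsf V_{\rm sh}=\frac{P(Pk+4)}{4(1+P)^2},\qquad \mathsf V_{\rm iid}=\frac{P(Pk+2P+4)}{4(1+P)^2}.$$
Their converse covers only these two ensembles. Later work, such as [3, 4], extends the second-order result to other models. I know of no sharper version for general noise.

More is known for Gaussian noise. The next term of $\log M^*$ is $\frac12\log n+O(1)$, by Polyanskiy, Poor and Verdú [6] and Tan and Tomamichel [7]. Yavas, Kostina and Effros [8] found the coefficient of $z^2$ in the $O(1)$ term, with different constants in their upper and lower bounds. See also [9] and its references for fourth-order sphere-packing bounds. To my knowledge, the constant gap between Shannon's random-coding and cone-packing bounds [5] has not been closed.

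### 1.3 New results

Let $\gamma=0.5772\ldots$ be Euler's constant.

**Theorem 1.**

(a) *If $\mathbb EZ_1^4<\infty$, then $\log M_\dagger=n\mathsf C-\sqrt{n\mathsf V_\dagger}\,z+o(\sqrt n)$ for both ensembles, and*
$$M_{\rm opt}/M_{\rm sh}\longrightarrow1 .$$

(b) *If $\mathbb EZ_1^6<\infty$, then for both ensembles*
$$\log M_\dagger=n\mathsf C-\sqrt{n\mathsf V_\dagger}\,z+\tfrac12\log n+a_\dagger(z^2-1)+b_\dagger-\gamma+o(1),$$
*and $\log M_{\rm opt}$ has the same expansion as $\log M_{\rm sh}$. The constants are*
$$\begin{aligned}
a_{\rm sh}&=\frac{P^2(P+2)k^2-4P(P-1)k+8(1+P^2)}{4(1+P)^2(Pk+4)}-\frac{P^2\mu}{12(1+P)(Pk+4)},\\
b_{\rm sh}&=\frac{P(P+2)k+2(1+P^2)}{4(1+P)^2}+\frac12\log\frac{2\pi P}{(1+P)^2},\\
a_{\rm iid}&=\frac{(P+2)(Pk+2)^2+4P(1+P)(2-k)}{4(1+P)^2(Pk+2P+4)}+\frac{P^2(8-\mu)}{12(1+P)(Pk+2P+4)},\\
b_{\rm iid}&=\frac{P(P+2)k+2}{4(1+P)^2}+\frac12\log\frac{\pi P(P+2)}{(1+P)^2}.
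\end{aligned}$$

Standard Gaussian noise has $k=2$ and $\mu=8$, which gives the following.

**Corollary.** *For the AWGN channel, with $\mathsf V_0=P(P+2)/(2(1+P)^2)$,*
$$\begin{aligned}
\log M^*(n,\varepsilon,P)={}&n\mathsf C-\sqrt{n\mathsf V_0}\,z+\frac12\log\frac{2\pi nP}{(1+P)^2}+\frac{P^3+4P^2+6P+6}{6(1+P)^2(P+2)}\,(z^2-1)\\
&+\frac{2P^2+2P+1}{2(1+P)^2}-\gamma+o(1).
\end{aligned}$$

For general noise, rotation invariance cannot be dropped from the definition of $M_{\rm opt}$. If $Z_i=\pm1$ and $P=2$, the code $\{\pm\sqrt2\}^n$ makes no NN errors and has rate $\log2>\mathsf C$.

The converse holds separately for each noise energy. For a codebook $\mathcal X$, let $e(\mathcal X,s)$ be its NN error probability when the noise is uniform on the sphere of radius $\sqrt{ns}$. Let $e_\dagger(M,s)$ be the average of this quantity over the ensemble $\dagger$ with $M$ words.

**Theorem 2.** *For each $P>0$ there is a sequence $\delta_n\to0$ such that, for every $M$, every codebook $\mathcal X$ of $M$ words in the ball of radius $\sqrt{nP}$, and every $s\in[\frac12,2]$,*
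$$e(\mathcal X,s)\ge e_{\rm sh}(M,s)-\delta_n/\sqrt n .$$

Theorem 2 rests on the fact that no arrangement of small caps of comparable radii covers appreciably more than a random one. Let $\sigma$ be the uniform probability measure on $\mathbb S^{n-1}$, and let $d=n-1$.

**Theorem 3.** *For every $A\ge1$ and $\eta>0$ there is $n_0$ with the following property. Let $n,N\ge n_0$. Let $C_1,\dots,C_m\subset\mathbb S^{n-1}$ be caps whose angular radii $\theta_i<\pi/2$ satisfy $N\le d\cot^2\theta_i\le AN$. Then*
$$\sigma\Big(\bigcup_iC_i\Big)\le1-\exp\Big(-\sum_i\sigma(C_i)\Big)+\eta .$$

In particular, **the largest fraction of $\mathbb S^{n-1}$ covered by $m$ caps of measure $1/m$ tends to $1-1/e$** as $n,m\to\infty$, at any relative speed. Indeed, $d\cot^2\theta\to\infty$ here, because caps with $\sqrt n\cos\theta$ bounded have measure bounded away from zero. Independent uniform centers give the matching lower bound.

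This answers a question of Hoehner and Kur [11, 12], which goes back to Erdős, Few and Rogers [10]. The upper bound in [10], for the Euclidean limit, is about $0.923$. The value $1-1/e$ is obtained in [12] for antipodal configurations with $\log m=o(\sqrt n)$. Coding requires exponentially many caps, with unequal radii and no symmetry.

**Related ideas.** Lemma 4 below is an approximate one-sided Šidák inequality. For a common threshold, Mulgund [13] proved an exact comparison of Gaussian maxima with the regular simplex. We need unequal thresholds and do not use his result. Our use of barycenters is in the spirit of Szarek and Werner [14]. The perturbation in Section 3 was suggested by quasi-stationarity arguments for competing particles [15]. Slicing a decoding integral into level sets is standard; see, for example, [16].

## 2. Gaussian half-spaces

**Lemma 4.** *For every $\eta\in(0,1)$ there is $T(\eta)$ with the following property. Let $g$ be a standard Gaussian vector in any dimension, let $u_1,\dots,u_m$ be unit vectors, and let $t_1,\dots,t_m\ge T(\eta)$. Then*
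$$\mathbb P\big(\langle g,u_i\rangle\le t_i\text{ for all }i\big)\ge\exp\Big(-\sum_iQ(t_i)\Big)-2\eta .$$

*Proof.* If two of the $u_i$ coincide, discard the one with the larger threshold. This only strengthens the claim, so we may assume the $u_i$ are distinct.

For positive thresholds, define
$$K=\{y:\langle y,u_i\rangle\le t_i\ \forall i\},\qquad v=\mathbb P(g\in K),\qquad f_i(s)=\frac{\mathbb P(g\in K\mid\langle g,u_i\rangle=s)}{v}.$$
Given $\langle g,u_i\rangle=t_i$, each other $\langle g,u_j\rangle$ is either a nondegenerate Gaussian or equals $-t_i<t_j$. Hence $v$ is continuously differentiable in the thresholds, with
$$w_i:=\partial_{t_i}\log v=\varphi(t_i)f_i(t_i).$$

**Step 1: the barycenter.** Let $\bar g=\mathbb E[g\mid g\in K]$ and $\beta_i=\langle\bar g,u_i\rangle$. Differentiate $\mathbb P(g+y\in K)$ at $y=0$ in two ways, first by shifting the density and then by shifting the thresholds. This gives $\bar g=-\sum_iw_iu_i$. Therefore
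$$\sum_iw_i\beta_i=-|\bar g|^2\le0.\tag{1}$$

**Step 2: one facet.** We choose $T(\eta)$ so that $v\ge\eta$ and $t_i\ge T(\eta)$ imply
$$f_i(t_i)\le(1+\eta)e^{t_i\beta_i}.\tag{2}$$
Drop the index $i$ and assume $f(t)>0$. The function $f$ vanishes beyond $t$. It is log-concave, because marginals of log-concave functions are log-concave (Prékopa [17]). Also
$$\int_{-\infty}^tf\varphi=1,\qquad\int_{-\infty}^tsf(s)\varphi(s)\,ds=\beta\le B:=1/\eta .$$

Choose $a\in\mathbb R$ so that $\tilde f(s)=f(t)e^{a(s-t)}$ satisfies $\int_{-\infty}^t\tilde f\varphi=1$. This is possible because the integral decreases continuously from $\infty$ to $0$ as $a$ increases. Then $\tilde f(s)\varphi(s)=\varphi(s-a)/\Phi(t-a)$.

By log-concavity, $\{s\le t:f(s)\ge\tilde f(s)\}$ is an interval containing $t$. If its left endpoint $s_0$ is finite, then $(s-s_0)(f-\tilde f)\ge0$ on $(-\infty,t]$. Otherwise $f=\tilde f$ almost everywhere on $(-\infty,t]$. In both cases
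$$\beta\ge\int_{-\infty}^ts\tilde f(s)\varphi(s)\,ds=a-\frac{\varphi(t-a)}{\Phi(t-a)}.$$

The right side increases with $a$, since its derivative is a variance. If $t\ge B+1$, its value at $a=B+1$ is at least $B+1-2\varphi(0)>B$. Thus $a<B+1$, and
$$\log f(t)=at-\frac{a^2}2-\log\Phi(t-a)\le t\beta+2t\varphi(t-B-1)-\log\Phi(t-B-1).$$
The last two terms tend to zero as $t\to\infty$. This proves (2).

**Step 3: interpolation.** Put $W=\sum_iw_i/t_i$ and $W_0=\sum_i\varphi(t_i)/t_i$. Suppose $v\ge\eta$ and all $t_i\ge T(\eta)$. The log-sum inequality, (2) and (1) give
$$W\log\frac W{W_0}\le\sum_i\frac{w_i}{t_i}\log\frac{w_i}{\varphi(t_i)}\le\sum_iw_i\beta_i+W\log(1+\eta)\le W\log(1+\eta).$$
So $W\le(1+\eta)W_0$.

Now move the thresholds along $t_i(\tau)=\sqrt{t_i^2+2\tau}$ for $\tau\ge0$, and let $\Lambda(\tau)=\sum_iQ(t_i(\tau))$. Then $(\log v)'=W$ and $\Lambda'=-W_0$, while $v\uparrow1$ and $\Lambda\downarrow0$. Let $\tau_0$ be the first $\tau\ge0$ with $v(\tau)\ge\eta$. Integrating over $[\tau_0,\infty)$ gives
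$$v(0)+\eta\ge v(\tau_0)\ge e^{-(1+\eta)\Lambda(\tau_0)}\ge e^{-(1+\eta)\Lambda(0)}\ge e^{-\Lambda(0)}-\eta.\qquad\blacksquare$$

## 3. Proof of Theorem 3

### 3.1 The measure of a cap

A cap of angular radius $\theta$ has measure
$$\Omega(\theta)=I_n^{-1}\int_0^\theta\sin^{d-1}\phi\,d\phi,\qquad I_n=\int_0^\pi\sin^{d-1}\phi\,d\phi\sim\sqrt{2\pi/n}.$$
The derivative of $\sin^d\theta/(d\cos\theta)$ is $(1+d^{-1}\tan^2\theta)\sin^{d-1}\theta$. Hence, for $0<\theta<\pi/2$,
$$\Omega(\theta)\le\frac{\sin^d\theta}{I_n\,d\cos\theta}\le\Big(1+\frac{\tan^2\theta}d\Big)\Omega(\theta).\tag{3}$$

Put $F(c)=\Omega(\arccos c)$, with $F(c)=0$ for $c\ge1$. By (3), at $c=\cos\theta$ the quantity $-cF'(c)/F(c)$ lies between $d\cot^2\theta$ and $d\cot^2\theta+1$. Since $\cot^2\theta$ increases with $c$, integration gives, for $\lambda\ge1$,
$$F(\lambda c)\le\lambda^{-d\cot^2\theta}F(c),\qquad F(c/\lambda)\le\lambda^{d\cot^2\theta+1}F(c).\tag{4}$$

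### 3.2 Reduction to half-spaces

We generate a uniform point of the sphere as a small Gaussian perturbation of another uniform point. At a suitable scale, the caps then look like remote half-spaces.

Let $x_i$ be the center of $C_i$, and put $c_i=\cos\theta_i$, $N_i=d\cot^2\theta_i$ and $\Lambda=\sum_iF(c_i)$. It suffices to prove the theorem for $\eta<1$ with error $4\eta$. Fix $\kappa$ so large that
$$\kappa/6\ge T(\eta),\qquad e^{-\kappa}\le\eta,\qquad\kappa e^{-\kappa^2/5}\le\eta .$$
The claim is trivial if $\Lambda>\kappa$, so assume $\Lambda\le\kappa$. Below, limits are taken as $n,N\to\infty$ with $A$ and $\kappa$ fixed. They are uniform over the families of caps.

Put $\alpha=\kappa^2/N$. Then $\alpha\to0$ and $\kappa^2\le\alpha N_i\le A\kappa^2$. Let $W$ be uniform on the sphere. Given $W$, let $g$ be standard Gaussian in $W^\perp$, and set
$$V=W+\sqrt{\alpha/d}\;g,\qquad\chi=|g|^2/d .$$
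Then $|V|^2=1+\alpha\chi$. By rotation invariance, $V/|V|$ is uniform and independent of $|V|$.

Let $\zeta=d^{-1/4}$ and $R=\sqrt{1+\alpha(1-\zeta)}$, and define the events $H_i=\{\langle x_i,V\rangle\ge Rc_i\}$. If $V/|V|\in C_i$ and $\chi\ge1-\zeta$, then $H_i$ occurs. By Chebyshev's inequality,
$$\sigma\Big(\bigcup_iC_i\Big)\le\mathbb P\Big(\bigcup_iH_i\Big)+\frac2{\sqrt d}.\tag{5}$$

We have $|V|^2/R^2\le\exp(\alpha(\chi-1+\zeta)_+)$ and $\alpha(N_i+1)/2\le A\kappa^2$. So (4) gives
$$\mathbb P(H_i)=\mathbb EF(Rc_i/|V|)\le F(c_i)\,\mathbb Ee^{A\kappa^2(\chi-1+\zeta)_+}=(1+o(1))F(c_i).\tag{6}$$
The last step holds because $\chi\to1$ in probability and every fixed exponential moment of $\chi$ stays bounded for large $d$.

Call $i$ *bad* if $w_i:=\langle x_i,W\rangle>(1+\alpha/4)c_i$, and *good* otherwise. By (4), once $\alpha$ is small,
$$\mathbb P(\text{some }i\text{ is bad})\le\sum_i(1+\alpha/4)^{-N_i}F(c_i)\le\kappa e^{-\kappa^2/5}\le\eta.\tag{7}$$

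Almost surely $|w_i|<1$. Given $W$, the event $H_i$ is a half-space for $g$ with threshold
$$t_i=\frac{D_i}{\sqrt{(\alpha/d)(1-w_i^2)}},\qquad D_i=Rc_i-w_i .$$
Since $R=1+(\frac12+o(1))\alpha$, every good $i$ has $D_i\ge\alpha c_i/5$. Moreover,
$$1-w_i^2\le1-c_i^2+2c_i(c_i-w_i)\le1-c_i^2+2c_iD_i .$$
Thus, for good $i$ and large $n$,
$$\frac1{t_i^2}\le\frac\alpha d\Big(\frac{1-c_i^2}{D_i^2}+\frac{2c_i}{D_i}\Big)\le\frac{25}{\alpha N_i}+\frac{10}d\le\frac{36}{\kappa^2}.$$

So $t_i\ge T(\eta)$ for all good $i$. Apply Lemma 4 to the good indices, conditionally on $W$. Then (7), Jensen's inequality and (6) give
$$\mathbb P\Big(\bigcup_iH_i\Big)\le3\eta+\mathbb E\Big[1-e^{-\sum_i\mathbb P(H_i\mid W)}\Big]\le3\eta+1-e^{-(1+o(1))\Lambda}.$$
Together with (5), this proves Theorem 3. $\blacksquare$

## 4. Proof of Theorem 2

Divide all vectors by $\sqrt n$. Codewords now satisfy $|x|\le\sqrt P$, and the noise is $\sqrt s\,U$ with $U\sim\sigma$. We may assume $n$ is large. In this section $c,K,\theta_0$ denote positive constants that depend only on $P$; the values of $c$ and $K$ may change from line to line. Put
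$$r^2=\max(P,s)+\tfrac12\min(P,s).$$
Each of $r^2-P$, $r^2-s$ and $P+s-r^2$ is at least $c$.

For $|x|=\sqrt P$, let $\Theta$ be the angle between $x$ and $x+\sqrt sU$, and let $u=\langle U,x\rangle/|x|$. Then
$$\cot\Theta=\frac{\sqrt P+\sqrt s\,u}{\sqrt{s(1-u^2)}},\qquad1-e_{\rm sh}(M,s)=\mathbb E(1-\Omega(\Theta))^{M-1}.\tag{8}$$

**Step 1: small codebooks.** At $u=0$ we have $\sin^2\Theta=s/(P+s)$. By concentration of $u$, outside an event of probability at most $e^{-cn}$,
$$\theta_0<\Theta<\pi/2,\qquad\sin^2\Theta\le e^{-c}s/r^2.\tag{9}$$
If $M\le n(r^2/s)^{n/2}$, then (3), (9) and the union bound show that $e_{\rm sh}(M,s)$ is exponentially small. The theorem is then trivial. So assume $M>n(r^2/s)^{n/2}$.

Let $x_1,\dots,x_m$ be the distinct codewords, where $m\le M$. Let $\mathcal V_i$ be their Voronoi cells, and put $Y_i=x_i+\sqrt sU$. Ties between distinct codewords have probability zero, so
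$$M(1-e(\mathcal X,s))=\sum_{i\le m}\mathbb P(Y_i\in\mathcal V_i).\tag{10}$$

**Step 2: outputs of norm at most $r$.** The set $\mathcal V_i\cap B(0,r)$ is convex and contains $x_i$. Whenever it contains $Y_i$, it contains the segment $[x_i,Y_i]$. Its volume is therefore at least $\mathbb P(Y_i\in\mathcal V_i,|Y_i|\le r)\operatorname{vol}B(0,\sqrt s)$. Summing over $i$ gives
$$\sum_i\mathbb P(Y_i\in\mathcal V_i,\ |Y_i|\le r)\le(r^2/s)^{n/2}\le M/n.\tag{11}$$

**Step 3: projecting the other outputs to the sphere.** Fix $|x|\le\sqrt P$. For a unit vector $\omega$, the function $\rho\mapsto|\rho\omega-x|^2$ is strictly increasing on $[r,\infty)$. It takes the value $s$ at some $\rho=\rho_x(\omega)>r$ exactly when $|r\omega-x|^2<s$. These directions form a set $D_x$, which is either empty or a cap centered at $x/|x|$.

For $\omega\in D_x$, let $\theta$ be the angle between $\omega$ and $x$, and let $\psi$ be the angle between $\omega$ and $\rho\omega-x$. Since $r<\rho\le\sqrt P+\sqrt s$,
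$$\cos\theta=\frac{\rho^2+|x|^2-s}{2\rho|x|}\ge c,\qquad\cos\psi=\frac{\rho^2+s-|x|^2}{2\rho\sqrt s}\ge c.\tag{12}$$

Let $Y=x+\sqrt sU$. By the area formula for radial projection, the measure $\mathbb P(Y/|Y|\in\cdot\,,|Y|>r)$ has $\sigma$-density
$$h_x(\omega)=\frac{(\rho/\sqrt s)^{n-1}}{\cos\psi}=\frac{2s^{1-n/2}\rho^n}{\rho^2+s-|x|^2}\quad\text{on }D_x,$$
and $h_x=0$ elsewhere.

For large $n$ this expression increases with $\rho$ on $(r,\sqrt P+\sqrt s]$. Also $\rho=|x|\cos\theta+\sqrt{s-|x|^2\sin^2\theta}$ decreases with $\theta$. Hence $h_x$ is a nonincreasing function of the angle, which we write as $h_x(\theta)$. Since $\rho\sin\theta\le\sqrt s$, (3) and (12) give
$$h_x(\theta)\,\Omega(\theta)\le K/\sqrt n.\tag{13}$$

Write $h_i$ and $\rho_i$ for the functions belonging to $x_i$. If $\rho_j(\omega)>\rho_i(\omega)$, then the point $\rho_i(\omega)\omega$ is strictly closer to $x_j$ than to $x_i$. For $i\ne j$, the set $\{\rho_i=\rho_j\}$ is $\sigma$-null, since it lies in the radial projection of the intersection of two distinct spheres. So for almost every $\omega$, at most one index $i$ has $\rho_i(\omega)\omega\in\mathcal V_i$. Therefore
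$$\sum_i\mathbb P(Y_i\in\mathcal V_i,\ |Y_i|>r)\le\int\max_ih_i\,d\sigma.\tag{14}$$

**Step 4: comparison with full power.** Let $h$ be the function $h_x$ for a fixed $x$ with $|x|=\sqrt P$. If $|Y_i|>r$, then $Y_i$ makes an acute angle with $x_i$, by (12). Lengthen $x_i$ to norm $\sqrt P$ while keeping $U$ fixed. This cannot decrease $|Y_i|$ or increase that angle. Hence, for every angular radius, the integral of $h_i$ over the cap about its center is at most the corresponding integral of $h$.

Applying this to the cap $\{h_i>y\}$ gives
$$\int(h_i-y)_+\,d\sigma\le\int(h-y)_+\,d\sigma\qquad(y\ge0).$$
Let $\omega_1,\dots,\omega_M$ be independent and uniform. Since $\max(a,y)=y+(a-y)_+$, we may replace the $h_i$ by $h$ one at a time, conditioning on the other variables. This gives
$$\begin{aligned}
\mathbb E\max_{i\le m}h_i(\omega_i)&\le\mathbb E\max_{i\le M}h(\omega_i)\\
&=M\int h\,(1-\Omega(\theta))^{M-1}d\sigma\le M(1-e_{\rm sh}(M,s)).
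\end{aligned}\tag{15}$$
The equality holds because the maximum is attained at the smallest angle. The last inequality follows from (8), since $h\,d\sigma$ is dominated by the law of the output direction.

Now put $\tilde h_i=\min(h_i,h_i(\theta_0))$. The same cap comparison and (9) give
$$\int(h_i-\tilde h_i)\,d\sigma\le\mathbb P(\Theta\le\theta_0)\le e^{-cn}.\tag{16}$$

**Step 5: applying the covering theorem at each level.** For $y>0$, let $\Lambda(y)=\sum_i\sigma\{\tilde h_i>y\}$. By (13),
$$\Lambda(y)\le\frac{KM}{y\sqrt n}.$$
Every nonempty set $\{\tilde h_i>y\}$ is a cap whose radius lies in $[\theta_0,\arccos c]$. So Theorem 3 applies with a fixed $A$ and with $N$ of order $n$. Its error $\eta_n\to0$ depends only on $n$ and $P$.

We also have the union bound, and $\Lambda\le1-e^{-\Lambda}+\Lambda^2$. Combining the two estimates,
$$\sigma\{\max_i\tilde h_i>y\}\le1-e^{-\Lambda(y)}+\min\Big(\eta_n,\frac{K^2M^2}{ny^2}\Big).$$
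Moreover,
$$1-e^{-\Lambda(y)}\le1-\prod_i\big(1-\sigma\{\tilde h_i>y\}\big)\le\mathbb P\big(\max_ih_i(\omega_i)>y\big).$$
Integrating over $y>0$ yields
$$\int\max_i\tilde h_i\,d\sigma\le\mathbb E\max_ih_i(\omega_i)+2KM\sqrt{\eta_n/n}.\tag{17}$$

Finally, (10), (11) and (14)–(17) give
$$1-e(\mathcal X,s)\le1-e_{\rm sh}(M,s)+\frac1n+e^{-cn}+2K\sqrt{\eta_n/n}.\qquad\blacksquare$$

## 5. Proof of Theorem 1

We return to the original scale. Put $S=|Z|^2/n$ and $T=\sqrt n(S-1)$.

For a rotation-invariant random codebook $\mathcal X$, an independent uniform rotation of the noise does not change the error probability. That probability is therefore $\mathbb Ee(\mathcal X,S)$. By (10) and convexity of the Voronoi cells, $e(\mathcal X,s)$ is nondecreasing in $s$.

Fix one of the two ensembles and drop the subscript $\dagger$. Its error probability $p(M)=\mathbb Ee(M,S)$ is nondecreasing in $M$. Define $x$ by
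$$\log(M-1)=n\mathsf C+\tfrac12\log n+\sqrt n\,x .$$
All estimates below are uniform for $x$ in a bounded set.

### 5.1 The pairwise error probability

Given the transmitted word $X$ and the output $Y$, let $\Psi$ be the probability that an independent codeword is closer to $Y$ than $X$ is. Put $L=-\log(-\log(1-\Psi))$. Let $\Gamma$ be the logarithm of an independent standard exponential variable, so that $\mathbb E\Gamma=-\gamma$. Then
$$1-(1-\Psi)^{M-1}=\mathbb P\big(L+\Gamma\le\log(M-1)\mid\Psi\big).\tag{18}$$
Also $L=-\log\Psi+O(\Psi)$ as $\Psi\to0$.

Let $G$ be standard normal. For the shell ensemble put $H=0$. For the i.i.d. ensemble put $H=(\chi^2_{n-1}-n+1)/\sqrt n$, independent of $G$. Define
$$\ell(t,G,H)=\beta G+\nu(H-t),\qquad\beta=\frac{\sqrt P}{1+P},\qquad\nu=\frac P{2(1+P)}.$$

**Lemma 5.** *Fix the noise energy $S=1+t/\sqrt n$, with $|t|\le\log n$. One can couple $L$ with $(G,H)$ so that, outside an event of probability $O(1/n)$, we have $|G|,|H|\le\log n$ and*
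$$L=n\mathsf C+\tfrac12\log n+\sqrt n\,\ell(t,G,H)+q(t,G,H)+o(1).$$
*The error terms have deterministic bounds, uniform in $t$. Here*
$$\begin{aligned}
q_{\rm sh}&=\frac{P(P+2)t^2+2\sqrt P(P-1)tG+2(1+P^2)G^2}{4(1+P)^2}+\frac12\log\frac{2\pi P}{(1+P)^2},\\
q_{\rm iid}&=\frac{\sqrt P\,tG+P(G^2-1)}{2(1+P)}+\frac{\big(2\sqrt PG+PH-P(P+2)t\big)^2}{4P(P+2)(1+P)^2}+\frac12\log(2\pi\mathsf V_0).
\end{aligned}$$

*Proof.* Standard Gaussian and chi-square tail bounds show that $|G|,|H|\le\frac12\log n$ with probability $1-O(1/n)$. We work on this event. The Taylor remainders in the expansions of $L$ are then $O(n^{-1/2}\log^3n)$.

*Shell ensemble.* Here $\Psi=\Omega(\Theta)$, with $\Theta$ as in (8) and $s=S$. The law of $\sqrt n\,u$ is within $O(1/n)$ of $N(0,1)$ in total variation (Diaconis and Freedman [18]). So we may take $u=G/\sqrt n$ outside an event of probability $O(1/n)$. By (3),
$$L=\frac n2\log\frac{P+S+2\sqrt{PS}\,u}{S(1-u^2)}+\log(\sin\Theta\cos\Theta)+\frac12\log(2\pi n)+o(1).$$
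We have $\sin\Theta\cos\Theta\to\sqrt P/(1+P)$. The first term equals
$$n\mathsf C+\sqrt n\,\ell+\frac{\sqrt P\,tG}{2(1+P)}-\frac{(t+2\sqrt PG)^2}{4(1+P)^2}+\frac{t^2}4+\frac{G^2}2+o(1).$$
Collecting terms gives $q_{\rm sh}$.

*I.i.d. ensemble.* Let $\sqrt PG$ be the component of $X$ along $Z$, and let $P\chi^2_{n-1}$ be the squared norm of the rest. With $y=|Y|^2/n$,
$$n(y-1-P)=\sqrt n\,(t+2\sqrt PG+PH)+\sqrt P\,tG+P(G^2-1)+o(1).\tag{19}$$
Fix $Y$, and let $R=|\bar X-Y|^2/2-nS/2$ for an independent codeword $\bar X$. Then $\Psi=\mathbb P(R\le0)$ and $\mathbb Ee^{-\lambda R}=e^{-nJ(\lambda)}$, where
$$J(\lambda)=\frac12\log(1+\lambda P)+\frac{\lambda y}{2(1+\lambda P)}-\frac{\lambda S}2 .$$
Direct calculation gives
$$J(1)=\mathsf C+\frac{y-1-P}{2(1+P)}-\frac{S-1}2,\qquad J'(1)=\frac{y-1-P}{2(1+P)^2}-\frac{S-1}2,$$
and $J''(1)=-\mathsf V_0+O(n^{-1/2}\log n)$. The concave function $J$ is therefore maximized at some $\lambda_*=1+O(n^{-1/2}\log n)$, and
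$$nJ(\lambda_*)=nJ(1)+\frac{nJ'(1)^2}{2\mathsf V_0}+o(1).\tag{20}$$

Tilt the law of $\bar X$ by $e^{-\lambda_*R}$. Under the tilted law, $R$ has mean zero and variance $n(\mathsf V_0+o(1))$. Rotate $Y$ to $(\sqrt y,\dots,\sqrt y)$. Then $R$ is a centered sum of $n$ i.i.d. half-squares of Gaussians with bounded mean and variance $v=P/(1+\lambda_*P)$.

For $n\ge4$, the characteristic function of $R/\sqrt n$ at $\zeta$ has modulus at most
$$(1+v^2\zeta^2/n)^{-n/4}\le(1+v^2\zeta^2/4)^{-1}.$$
By the central limit theorem and Fourier inversion, the density $f_n$ of $R/\sqrt n$ converges uniformly to that of $N(0,\mathsf V_0)$. This holds along every admissible sequence $(y,S)$, and hence uniformly in these parameters. Thus
$$\Psi=\frac{e^{-nJ(\lambda_*)}}{\sqrt n}\int_0^\infty e^{-\lambda_*w}f_n(-w/\sqrt n)\,dw=\frac{e^{-nJ(\lambda_*)}}{\sqrt{2\pi n\mathsf V_0}}\,(1+o(1)).$$
Substituting (19) and (20) gives $q_{\rm iid}$. $\blacksquare$

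### 5.2 The error probability to order $n^{-1/2}$

Let $g_*=(x+\nu(t-H))/\beta$, which solves $\ell(t,g_*,H)=x$. Write $q_*=q(t,g_*,H)$. Since $t$ is an affine function of $g_*$ and $H$ with bounded coefficients, there is a constant $K$ with
$$\varphi(g_*)(1+|q_*|)\le K(1+H^2)e^{-g_*^2/4}.\tag{21}$$
The right side is uniformly integrable, because $\mathbb EH^4$ is bounded.

We claim that, uniformly over **all** $t\ge-\sqrt n$,
$$e(M,1+t/\sqrt n)=\mathbb E_H\Big[\Phi(g_*)-\frac{\varphi(g_*)(q_*-\gamma)}{\beta\sqrt n}\Big]+o(n^{-1/2}).\tag{22}$$

First let $|t|\le\log n$. Work on the event of Lemma 5 and assume $|\Gamma|\le\log n$. The excluded event has probability $O(1/n)$. On the remaining event,
$$q(t,G,H)-q_*=O(\log n)\,(G-g_*),\qquad q_*=O(\log^2n).$$
So the event in (18) lies between the two events
$$G\le g_*-\frac{q_*+\Gamma}{\beta\sqrt n}\pm o(n^{-1/2}).$$
Integrate over $G$, expand $\Phi$ to first order, and then integrate over $\Gamma$ and $H$. By (21) and the integrability of $\Gamma$, removing the truncations costs $o(n^{-1/2})$. This proves (22) for $|t|\le\log n$.

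Next, (21) and the tail bound for $H$ show that the right side of (22) is $1+o(n^{-1/2})$ uniformly for $t\ge\log n$. Likewise it is $o(n^{-1/2})$ uniformly for $t\le-\log n$. The left side behaves in the same way, by monotonicity in $t$ and the cases $t=\pm\log n$. This proves the claim.

Now assume $\mathbb EZ_1^4<\infty$ and set $t=T$, independent of $(G,H)$. The vector $(T,G,H)$ converges in law to a centered Gaussian vector $\Xi$ with independent coordinates. Their variances are $(k,1,0)$ for the shell ensemble and $(k,1,2)$ for the i.i.d. ensemble. In each case $\ell(\Xi)$ has variance $\mathsf V=\mathsf V_\dagger$. Let $\varphi_{\mathsf V}$ be its density, and let $F_n$ be the distribution function of $\ell(T,G,H)$.

We have $\mathbb E\Phi(g_*)=F_n(x)$. Weak convergence and (21) give
$$F_n'(x)=\frac{\mathbb E\varphi(g_*)}\beta\to\varphi_{\mathsf V}(x),\qquad\frac{\mathbb E[\varphi(g_*)q_*]}\beta\to\varphi_{\mathsf V}(x)\,\mathbb E[q(\Xi)\mid\ell(\Xi)=x].\tag{23}$$
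These limits hold along every sequence $x_n\to x$, so they are locally uniform.

The polynomial $q$ is a constant plus a quadratic form $q_2$. Let $\mathbf m=\mathbb E[\ell(\Xi)\Xi]$. Since $\Xi-\ell(\Xi)\mathbf m/\mathsf V$ is centered and independent of $\ell(\Xi)$,
$$\mathbb E[q(\Xi)\mid\ell(\Xi)=x]=\mathbb Eq(\Xi)+\Big(\frac{x^2}{\mathsf V}-1\Big)\frac{q_2(\mathbf m)}{\mathsf V}.$$
The formulas in Lemma 5 give $\mathbb Eq(\Xi)=b_\dagger$. Averaging (22) over $T$ therefore yields
$$p(M)=F_n(x)-\frac{\varphi_{\mathsf V}(x)}{\sqrt n}\Big[b_\dagger-\gamma+\Big(\frac{x^2}{\mathsf V}-1\Big)\frac{q_2(\mathbf m)}{\mathsf V}\Big]+o(n^{-1/2}).\tag{24}$$

### 5.3 Proof of part (a)

By (24), $p(M)=\Phi(x/\sqrt{\mathsf V})+o(1)$. Monotonicity in $M$ gives the second-order expansions.

Now take the shell ensemble and fix $\delta>0$. Put $M_0=M_{\rm sh}+1$ and $M_1=\lceil e^\delta M_0\rceil$. Then $p(M_0)>\varepsilon$. The values of $x$ for $M_0$ and $M_1$ both tend to $-\sqrt{\mathsf V}z$, and they differ by $(\delta+o(1))/\sqrt n$. By (23) and (24),
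$$p(M_1)\ge\varepsilon+\frac{\delta\,\varphi_{\mathsf V}(\sqrt{\mathsf V}z)+o(1)}{\sqrt n}.$$

Chebyshev's inequality gives $\mathbb P(S\notin[\frac12,2])\le4k/n$. By Theorem 2, every rotation-invariant, power-constrained random codebook with $M\ge M_1$ words has error probability at least
$$p(M_1)-\frac{\delta_n}{\sqrt n}-\frac{4k}n .$$
This exceeds $\varepsilon$ for large $n$. Hence $M_{\rm sh}\le M_{\rm opt}<M_1$. Since $\delta$ is arbitrary, $M_{\rm opt}/M_{\rm sh}\to1$.

### 5.4 Proof of part (b)

Assume $\mathbb EZ_1^6<\infty$. The variable $\nu(H-T)$ is $n^{-1/2}$ times a sum of independent centered variables. These have at most two distinct laws, each with a finite third moment.

Let $\phi_n$ be its characteristic function, and let $v_0=\mathsf V-\beta^2$. Put $\kappa_3=-\nu^3\mu$ for the shell ensemble and $\kappa_3=\nu^3(8-\mu)$ for the i.i.d. ensemble. Taylor expansion gives, for each $\zeta$,
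$$\sqrt n\big(\phi_n(\zeta)-e^{-v_0\zeta^2/2}\big)\to\tfrac16\kappa_3(i\zeta)^3e^{-v_0\zeta^2/2}.$$
The left side has modulus at most $K(\zeta^2+|\zeta|^3)$. To see this, replace the summands one at a time by Gaussians of the same variance, and note that the total variance is $v_0+O(1/n)$.

The characteristic function of $\ell(T,G,H)$ is $e^{-\beta^2\zeta^2/2}\phi_n(\zeta)$. The Gaussian factor allows dominated convergence in the inversion formula for distribution functions, so no non-lattice condition is needed. Uniformly in $x$,
$$F_n(x)=\Phi\Big(\frac x{\sqrt{\mathsf V}}\Big)-\frac{\varphi_{\mathsf V}(x)}{\sqrt n}\,\frac{\kappa_3}{6\mathsf V}\Big(\frac{x^2}{\mathsf V}-1\Big)+o(n^{-1/2}).\tag{25}$$

The vector $\mathbf m$ is
$$\mathbf m_{\rm sh}=\frac{(-Pk,\,2\sqrt P,\,0)}{2(1+P)},\qquad\mathbf m_{\rm iid}=\frac{(-Pk,\,2\sqrt P,\,2P)}{2(1+P)}.$$
Substitution shows that $q_2(\mathbf m)/\mathsf V$ and $\kappa_3/(6\mathsf V)$ are the first and second terms in the definition of $a_\dagger$.

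Take $x=-\sqrt{\mathsf V}z+w/\sqrt n$ with $w$ bounded. By (24) and (25),
$$p(M)=\varepsilon+\frac{\varphi_{\mathsf V}(\sqrt{\mathsf V}z)}{\sqrt n}\Big(w-a_\dagger(z^2-1)-b_\dagger+\gamma+o(1)\Big).$$
Since $M$ is exponentially large, rounding it to an integer changes $w$ by $o(1)$. By monotonicity of $p$, the largest $M$ with $p(M)\le\varepsilon$ has
$$w=a_\dagger(z^2-1)+b_\dagger-\gamma+o(1).$$
This is the stated expansion. Part (a) transfers it from $M_{\rm sh}$ to $M_{\rm opt}$. $\blacksquare$

**Remark.** For Gaussian noise and equal-energy codes, Shannon's cone-packing bound [5] is $\varepsilon\ge\mathbb P(\Omega(\Theta)>1/M)$. It is evaluated by the same computation with $\Gamma$ replaced by $0$, which removes the term $-\gamma$. So at fixed $\varepsilon$ the cone-packing bound overestimates the optimal code size by a factor tending to $e^\gamma\approx1.781$, while the random-coding bound is asymptotically exact.
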